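# The Erdős–Lovász Tihany conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Erdős–Lovász Tihany conjecture asserts that if $s,t\ge2$ and $\omega(G)<\chi(G)=s+t-1$, then $G$ has two vertex-disjoint subgraphs with chromatic numbers at least $s$ and $t$. We disprove it for every $s\ge 2$ and all sufficiently large $t$. The case $s=2$ disproves the Double-Critical Graph Conjecture. A second, independent construction gives non-complete double-critical graphs with independence number three and arbitrarily large ratio $\chi/\omega$.

## 1. Introduction

Graphs are finite and simple, and colourings are proper. A graph $G$ is *$(s,t)$-splittable* if $V(G)$ has a partition $(S,T)$ with $\chi(G[S])\ge s$ and $\chi(G[T])\ge t$. The following conjecture was posed at the 1966 Tihany colloquium [5].

**Erdős–Lovász Tihany Conjecture.** If $s,t\ge2$ and $\omega(G)<\chi(G)=s+t-1$, then $G$ is $(s,t)$-splittable.

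A connected graph is *double-critical* if deleting the two ends of any edge lowers its chromatic number by two. The case $s=2$ is the Double-Critical Graph Conjecture: every double-critical graph is complete.

**Previous results.** The conjecture holds for the pairs $(2,2)$, $(2,3)$, $(2,4)$, $(3,3)$, $(3,4)$ and $(3,5)$, by work of Brown and Jung [2], Mozhan [9] and Stiebitz [12, 13]. For all pairs, it holds for:

- line graphs (Kostochka and Stiebitz [7]);
- quasi-line graphs and graphs with independence number two (Balogh, Kostochka, Prince and Stiebitz [1]);
- even-hole-free graphs (Song [11], which also summarises the literature up to July 2026).

Chudnovsky, Fradkin and Plumettaz [3] proved that every claw-free graph with $\chi>\omega$ has a clique $F$ with $|F|\le5$ and $\chi(G-F)>\chi(G)-|F|$. Longbrake and Tariq [8] proved the conjecture for graphs containing $K_s$ when $s\le t\le s+2$, and for claw-free graphs containing $K_s$ when $s\le t\le4s-3$. To our knowledge, no counterexample was known for any pair.

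**New results.**

**Theorem 1.** For every $s\ge2$ and all sufficiently large $k$, there is a graph $G$ with $\omega(G)<\chi(G)=k$ such that

- **(a)** $\chi(G-F)=k-|F|$ for every clique $F$ with $|F|\le s$;
- **(b)** every $K_s$-free induced subgraph of $G$ is perfect.

In particular, $G$ is not $(s,k+1-s)$-splittable.

The last statement follows from the first two. If $\chi(G[S])\ge s$, then $S$ contains an $s$-clique by (b), and so $\chi(G-S)\le k-s$ by (a).

For $s\ge3$ these graphs have no odd holes, in contrast with Song's theorem. Part (a) shows that the theorem of [3] fails for general graphs, whatever constant replaces $5$. It also disproves the $K_\ell$-critical graph conjecture of [8] for every $\ell\ge2$.

**Theorem 2.** For every $\varepsilon>0$ and all sufficiently large $k$, there is a double-critical graph $G$ on $3k-6$ vertices with $\chi(G)=k$, $\alpha(G)=3$ and $\omega(G)\le\varepsilon k$.

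Thus the theorem of [1] for independence number two is best possible. Moreover, strengthening the hypothesis to $\chi\ge C\omega$ does not rescue the conjecture.

Sections 2–5 prove Theorem 1. The only deep result used there is the Strong Perfect Graph Theorem, which is needed only for (b) with $s\ge3$. Sections 6–8 prove Theorem 2 and can be read independently.

Two vertex sets are *complete* to each other if all edges between them are present, and *anticomplete* if none is.

## 2. The construction for Theorem 1

The graph is assembled from many *sites*. Each site has a *core* and a family of large cliques called *bags*. Within its own core, a bag sees only a small clique $K$. When that bag is part of the obstruction to colouring, deleting vertices of $K$ saves colours. Which bag is part of the obstruction is decided by *switches* in the cores of neighbouring sites. Each decision can be made from any of $s+1$ sites, so no small clique can interfere with all of them.

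Fix $s\ge2$ and put
$$\delta=2s,\qquad p=s(s+2)\delta,\qquad y=p+\delta,\qquad q=(s+1)y,\qquad g=(s+1)q .$$
Let $w$ be sufficiently large in terms of $s$.

### Switches

A *switch* $J$ has as vertices the cells of an array with $p$ rows and $q$ columns, together with vertices $v_{x,0},\dots,v_{x,2s}$ for each column $x$. All pairs are adjacent except:

- two cells in the same row or the same column;
- $v_{x,0}$ and a cell in column $x$;
- $v_{x,j}$ and $v_{x,j+1}$.

The $q$ vertices $v_{x,2s}$ are the *ends*. Partition them into sets $Z^0,\dots,Z^s$ of size $y$.

**Lemma 3.**

1. $J$ has a $g$-colouring. It also has a $(g+p)$-colouring in which each end is a colour class by itself.
2. Every colouring of $J$ uses at least $g+p$ colours, or uses at least $g$ colours on the vertices other than the ends.

*Proof.* For the first colouring, take as classes each column $x$ together with $v_{x,0}$, and the pairs $\{v_{x,2j-1},v_{x,2j}\}$ for $1\le j\le s$. For the second, take the rows, the pairs $\{v_{x,2j-2},v_{x,2j-1}\}$ for $1\le j\le s$, and the single ends.

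Now consider any colouring. Suppose some row has $q$ different colours. The $qs$ vertices $v_{x,j}$ with $j$ odd form a clique complete to that row, so $g$ colours appear away from the ends.

Otherwise each row has a repeated colour. A vertex outside a row is non-adjacent to at most one of its cells, so that colour appears only in that row. The $g$ vertices $v_{x,j}$ with $j$ even form a clique, so at least $g+p$ colours are used. ∎

### Sites and links

We need a finite bipartite graph $T$, whose two kinds of nodes are called *sites* and *links*, with the following properties.

- Each link has $s+2$ neighbours: one *head* and $s+1$ *tails*.
- Each site $a$ is the head of a set $\mathrm{In}(a)$ of $w$ links, and a tail of a set $\mathrm{Out}(a)$ of $(s+1)w$ links.
- The sites are divided into two *sides*, and the tails of each link lie on the side opposite to its head.
- $T$ has girth greater than $2s$. In particular, two links share at most one site.

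If parallel edges are allowed, the first three properties can be met with two sites and $2w$ links. These properties pass to covering graphs, so it suffices to find a finite cover of large girth.

A multigraph $(V,E)$ has a cover on $V\times\mathbb Z_2^E$ in which an edge $e=uv$ lifts to the edges $(u,x)(v,x+\mathbf 1_e)$. A cycle in this cover projects to a closed non-backtracking walk that uses every edge an even number of times. So the girth at least doubles, and iteration gives $T$.

### Cores and link cliques

The *core* $H_a$ of a site $a$ consists of a switch $J_{a,e}$ for each $e\in\mathrm{Out}(a)$ and a clique $I_e$ of size $y$ for each $e\in\mathrm{In}(a)$. Write $Z^i_{a,e}$ for the sets of ends of $J_{a,e}$.

For a link $e$, let $M_e$ be the union of the following disjoint cliques of size $y$: one clique $M_e^*$, and one clique $M_e^\iota$ for each function $\iota$ from the tails of $e$ to $\{0,\dots,s\}$.

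Among all these vertices, every pair is adjacent except for the non-edges inside switches and the following.

- **(N1)** Distinct cliques of the same link are anticomplete.
- **(N2)** $M_e^*$ is anticomplete to $I_e$.
- **(N3)** $M_e^\iota$ is anticomplete to $Z_{b,e}^{\iota(b)}$ for each tail $b$ of $e$.

By Lemma 3, each core can be coloured with
$$\theta=(s+1)wg+wy$$
colours so that each vertex of each $I_e$ is a class by itself.

### Bags

For each site $a$ and each non-empty $A\subseteq\mathrm{In}(a)$, we shall choose a clique $K_{a,A}\subseteq H_a$ of size at most $s$ and a function $i_{a,A}:\mathrm{Out}(a)\to\{0,\dots,s\}$ such that
$$K_{a,A}\cap I_e=\emptyset\quad(e\in A),\qquad K_{a,A}\cap Z_{a,e}^{\,i_{a,A}(e)}=\emptyset\quad(e\in\mathrm{Out}(a)).\tag{1}$$
We then add a clique $B_{a,A}$, called a *bag*, of size
$$|B_{a,A}|=\theta-p|A|-|K_{a,A}| .$$
It is anticomplete to the following sets and complete to everything else.

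- **(B1)** The other bags at $a$, and $H_a\setminus K_{a,A}$.
- **(B2)** $M_e^*$ for $e\in\mathrm{In}(a)\setminus A$, and every $M_e^\iota$ for $e\in A$.
- **(B3)** Every $M_e^\iota$ with $e\in\mathrm{Out}(a)$ and $\iota(a)\ne i_{a,A}(e)$.

This defines $G$. Let $V_a$ be the union of $H_a$ and the bags at $a$. Condition (1) implies:

**(∗)** A link clique that is complete to $B_{a,A}$ is also complete to $K_{a,A}$.

**Lemma 4.** The choices can be made so that, for every site $a$ and every clique $F$ of $G$ with $|F|\le s$, the set $F\cup B_{a,A}$ is a clique for some $A$.

*Proof.* Let $U_a$ be the union of $H_a$ and the sets $M_e$ for the links $e$ incident with $a$. Then $|U_a|=O(w)$, so $U_a$ contains $O(w^s)$ cliques $E$ of size at most $s$, including the empty one.

Call a non-empty $A\subseteq\mathrm{In}(a)$ *suitable* for $E$ if, for each $e\in\mathrm{In}(a)$:

- $e\in A$ whenever $E$ meets $M_e^*$;
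- $e\notin A$ whenever $E$ meets $I_e$ or some $M_e^\iota$.

By (N1) and (N2) these requirements are consistent. They concern at most $s$ links, so at least $2^{w-s}-1$ sets are suitable. Since $w$ is large, we can assign distinct suitable sets to all the cliques $E$.

If $A$ is assigned to $E$, put $K_{a,A}=E\cap H_a$. For $e\in\mathrm{Out}(a)$, put $i_{a,A}(e)=\iota(a)$ if $E$ meets $M_e^\iota$. If $E$ meets no such clique, take any index $i$ for which $E$ misses $Z^i_{a,e}$; there is one because $|E|\le s$. Then (1) holds by (N3), and $E$ is complete to $B_{a,A}$. For each unassigned $A$, take $K_{a,A}=\emptyset$ and any function $i_{a,A}$.

Now let $F$ be given. If $F$ meets a bag at $a$, that bag works. Otherwise use the bag assigned to $F\cap U_a$. ∎

Fix such choices, and put
$$k_0=\theta\cdot\#\{\text{sites}\}+y\cdot\#\{\text{links}\}.$$

## 3. The lower bound

**Proposition 5.** $\chi(G)\ge k_0$.

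*Proof.* Fix a colouring of $G$. Call a switch *on* if it receives at least $g+p$ colours, and *off* otherwise. Write $b\to a$ if $J_{b,e}$ is on for some link $e$ with tail $b$ and head $a$.

There is a set $\mathcal A$ of sites such that
$$a\in\mathcal A\iff\text{no }b\in\mathcal A\text{ satisfies }b\to a.\tag{2}$$
This is the bipartite case of Richardson's theorem on kernels [10], and the proof is short. For a subset $S$ of the first side, let $f(S)$ be the set of sites on the second side that receive no arrow from $S$. Define $f'$ in the same way with the sides exchanged. Both maps reverse inclusion, so $f'\circ f$ is monotone and has a fixed point $S$. Take $\mathcal A=S\cup f(S)$.

Call a link $e$ *accepted* if $J_{b,e}$ is on for some tail $b\in\mathcal A$. Let $A_a$ be the set of accepted links with head $a$. By (2), $A_a=\emptyset$ exactly when $a\in\mathcal A$.

Select the following sets of vertices.

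- For $a\notin\mathcal A$, select the clique $B_{a,A_a}\cup K_{a,A_a}$. It has size $\theta-p|A_a|$.
- For $a\in\mathcal A$, select $H_a$ minus the ends of its off switches. By Lemma 3 this set receives at least $\theta+pn_a$ colours, where $n_a$ is the number of on switches in $H_a$.
- For an accepted link $e$, select $M_e^*$.
- For any other link $e$, select a clique $M_e^\iota$ with $\iota(b)=i_{b,A_b}(e)$ for all tails $b\notin\mathcal A$.

These sets are pairwise complete. Only a link and an incident site need checking. For a site outside $\mathcal A$, use (B2), (B3) and (∗). If the head of $e$ is in $\mathcal A$, then $e$ is not accepted, so (N2) does not arise. If a tail $b$ is in $\mathcal A$ and some $M_e^\iota$ was selected, then $J_{b,e}$ is off. Its ends were omitted, so (N3) does not arise.

The number of colours is therefore at least
$$k_0+p\Big(\sum_{a\in\mathcal A}n_a-\#\{\text{accepted links}\}\Big)\ge k_0 .\qquad∎$$

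## 4. Deleting a small clique

**Proposition 6.** If $F$ is a clique with $|F|\le s$, then $\chi(G-F)\le k_0-|F|$.

*Proof.* Let each vertex of $F$ *mark* sites as follows:

- a vertex in $V_a$ marks $a$;
- a vertex in $M_e^*$ marks the head of $e$;
- a vertex in some $M_e^\iota$ marks the head and all tails of $e$.

At most $s(s+2)$ sites are marked. For each marked $a$, Lemma 4 gives a set $A_a$ such that $F\cup B_{a,A_a}$ is a clique. Write $B_a=B_{a,A_a}$ and $K_a=K_{a,A_a}$. By (B1), $F\cap V_a\subseteq B_a\cup K_a$.

In this proof, call a link *accepted* if it lies in one of the sets $A_a$. By (B2), $F\cap M_e\subseteq M_e^*$ if $e$ is accepted, and $F\cap M_e^*=\emptyset$ otherwise.

Let $e$ be accepted. Two links share at most one site, so each vertex of $F$ marks at most one tail of $e$. Hence we can choose an unmarked tail $b(e)$.

For an unmarked site $b$, let $n_b$ be the number of accepted links $e$ with $b(e)=b$. These links have distinct marked heads, so
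$$\delta n_b\le\delta s(s+2)=p.\tag{3}$$

Put $f_e=|F\cap M_e|$. We use the following disjoint palettes:

- $\theta+pn_b$ colours for each unmarked site $b$;
- $\theta-p|A_a|-|F\cap V_a|$ colours for each marked site $a$;
- a set $P_e$ of $y-f_e$ colours for each link $e$.

Since $\sum_b n_b=\sum_a|A_a|$, there are $k_0-|F|$ colours in all.

**Step 1: the main part of each site.** At a marked site $a$, give the vertices of $(B_a\cup K_a)\setminus F$ distinct colours from its palette.

At an unmarked site $b$, colour $H_b$ from its palette. Use the $(g+p)$-colouring of Lemma 3 on the switches $J_{b,e}$ with $b(e)=b$, and the $g$-colouring on the other switches.

**Step 2: the links.** There are three cases.

*The link $e$ is accepted.* Colour $M_e^*\setminus F$ with $P_e$. Colour each $M_e^\iota$ with the $y$ colours of $Z_{b,e}^{\iota(b)}$, where $b=b(e)$. This is proper by (N1) and (N3).

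*The link $e$ is not accepted and $f_e=0$.* Colour each of its cliques with $P_e$.

*The clique $F$ meets $M_e^\iota$.* All sites incident with $e$ are marked. At each such site $a$, *reserve* for $e$ a set of $f_e$ colours of $B_a\setminus F$, using disjoint sets for different links. Colour $M_e^\iota\setminus F$ with $P_e$.

Each other clique of $e$ is anticomplete to $B_a$ for some incident site $a$. For $M_e^*$, take the head. For $M_e^\kappa$ with $\kappa\ne\iota$, take a tail $a$ with $\kappa(a)\ne\iota(a)$, noting that $\iota(a)=i_{a,A_a}(e)$. Colour the clique with $P_e$ and the colours reserved for $e$ at that site.

**Step 3: the bags at an unmarked site $b$.** For the bag $B_{b,A}$, discard from the palette of $b$ the colours that appear on $K_{b,A}$. Also discard the colours of $Z_{b,e}^{\,i_{b,A}(e)}$ for the $n_b$ links with $b(e)=b$.

By (B1) and (B3), no neighbour of the bag has one of the remaining colours. By (3), their number is at least
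$$\theta+pn_b-yn_b-|K_{b,A}|\ \ge\ \theta-p-|K_{b,A}|\ \ge\ |B_{b,A}| .$$
So the bag can be coloured. Different bags at $b$ are anticomplete, and do not interfere with one another.

**Step 4: the rest of a marked site $a$.** Let $C_a$ be the set of unreserved colours of $B_a\setminus F$. For every $D\subseteq A_a$,
$$|C_a|+\sum_{e\in D}|P_e|\ \ge\ \theta-p|A_a|+y|D|-\delta.\tag{4}$$
Indeed, $|K_a|\le s$, and each vertex of $F$ reduces the left side by at most one. So far, the colours of $C_a$ appear only on $B_a$. For $e\in A_a$, the colours of $P_e$ appear only on $M_e^*$.

Take a $\theta$-colouring of $H_a$ in which the vertices of the cliques $I_e$ are singleton classes. For each $e\in A_a$, assign the colours of $P_e$ to distinct vertices of $I_e$. Assign distinct colours of $C_a$ to the remaining classes. There are enough colours, because the right side of (4) for $D=A_a$ is $\theta+\delta(|A_a|-1)\ge\theta$. Use this assignment on $H_a\setminus K_a$. It is proper by (B1) and (N2).

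Finally consider a bag $B_{a,A}$ with $A\ne A_a$. Offer it the colours in $C_a$ and in $P_e$ for $e\in A_a\setminus A$, except those appearing on $K_{a,A}$. By (B1) and (B2), no neighbour of the bag has an offered colour. By (4), the number offered is at least
$$|B_{a,A}|+p\,|A\setminus A_a|+\delta\,|A_a\setminus A|-\delta\ \ge\ |B_{a,A}| .$$
So these bags can also be coloured. In this step a palette $P_e$ is used only at the head of $e$, so different sites do not interfere. This completes the colouring of $G-F$. ∎

Deleting $|F|$ vertices lowers the chromatic number by at most $|F|$. Propositions 5 and 6 therefore give $\chi(G)=k_0$ and property (a). In particular, $G$ is vertex-critical. It is not complete, so $\omega(G)<k_0$. This already disproves the Double-Critical Graph Conjecture.

## 5. Subgraphs without an $s$-clique

**Proposition 7.** Every $K_s$-free induced subgraph of $G$ is perfect.

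*Proof.* By the Strong Perfect Graph Theorem [4], an imperfect graph has an induced odd cycle of length at least five, or the complement of one. Suppose that $O$ is such an induced subgraph of $G$, and that $O$ is $K_s$-free. We use three elementary facts about $O$.

1. Its complement $\overline O$ is connected and has no clique cutset.
2. There are no distinct vertices $u,v$ with $N_O(u)\setminus\{v\}\subseteq N_O(v)$.
3. Every vertex has two non-adjacent neighbours, and at least two non-neighbours.

By fact 2, $O$ contains at most one vertex of each link clique. Thus $O\cap M_e$ is a clique of $\overline O$ for each link $e$.

*$O$ meets exactly one set $V_a$.* The sets $V_a$ are pairwise complete, and so are the sets $M_e$. Hence $O$ meets at most $s-1$ sets of each kind. Every non-edge of $G$ lies within one node of $T$ or between adjacent nodes. The nodes that $O$ meets therefore induce a connected subgraph of $T$, and by the girth condition this is a tree.

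If the tree contained two sites, some link $e$ would separate them. Then $O\cap M_e$ would be a clique cutset of $\overline O$, contrary to fact 1. Also, $O$ is not contained in a single $M_e$. So $O$ lies in the union of one set $V_a$ and the sets $M_e$ for links incident with $a$.

*$O$ meets no bag.* Suppose that $O$ has a vertex in $B_{a,A}$, and let $u,v$ be non-adjacent neighbours of that vertex in $O$. By (B1) and (∗), $u$ and $v$ lie in different cliques of one link $e$.

If $e\in\mathrm{In}(a)$, both lie in cliques of the form $M_e^\iota$, and they have the same neighbours in $O$. If $e\in\mathrm{Out}(a)$, there are two possibilities. If both lie in cliques $M_e^\iota$ with $\iota(a)=i_{a,A}(e)$, they again have the same neighbours in $O$. Otherwise one lies in $M_e^*$ and is complete to $O\setminus M_e$. Each case contradicts fact 2.

*The remaining cases.* Since $\overline O$ is connected, either $O\subseteq I_e\cup M_e$ or $O\subseteq J_{a,e}\cup M_e$ for some $e$. In the first case $O$ is the union of a clique and a stable set, so it is perfect, a contradiction.

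In the second case, suppose that $O$ contains some $v_{x,j}$ with $0<j<2s$. The only possible non-neighbours of this vertex in $O$ are $v_{x,j-1}$ and $v_{x,j+1}$. Applying fact 3 repeatedly, we see that $O$ contains all of $v_{x,0},\dots,v_{x,2s}$. These vertices include a $K_{s+1}$, a contradiction.

So $O$ contains no such vertex. Connectivity of $\overline O$ leaves two possibilities. If $O$ consists of ends and vertices of $M_e$, it is again the union of a clique and a stable set. If $O$ consists of cells and vertices $v_{x,0}$, it is the complement of the line graph of a bipartite graph. Both kinds of graph are perfect, which is the final contradiction. ∎

This proves Theorem 1 for $k=k_0$. Adding a vertex adjacent to all others raises $\chi$ and $\omega$ by one and preserves (a) and (b). Theorem 1 follows for every $k\ge k_0$. ∎

## 6. Independence number three: an additive reduction

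The notation from here on is independent of Sections 2–5. The obstruction to colouring will be a congruence, in the spirit of Gomory's group relaxation of an integer program and of divisibility barriers for hypergraph matchings.

Let $\Lambda$ be a finite abelian group, $X\subseteq\Lambda$ a non-empty set, and $\tau\in\Lambda$. A *line* is a triple of points of $X$, not assumed distinct, with sum $0$. Two distinct points are *collinear* if they lie on a common line. We shall arrange the following.

- **(X1)** Every line has three distinct points, every point lies on a line, and any three pairwise collinear points form a line.
- **(X2)** $\tau\notin X+X+X$.
- **(X3)** If $x,y\in X$, possibly equal, and $-x-y\notin X$, then $\tau+x+y\in X+X$.
- **(X4)** Every $n\in\mathbb Z^X$ with $\sum n_xx=0$ and $3\mid\sum n_x$ is an integer combination of incidence vectors of lines.

We identify lines with their incidence vectors and write $e_x$ for unit vectors. For $w\in\mathbb N^X$, let $G(w)$ have $w_x$ vertices labelled $x$ for each $x\in X$. Two vertices are adjacent unless their labels are distinct and collinear.

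**Lemma 8.** Assume (X1)–(X4). There is $w^0\in\mathbb N^X$ with the following property. If $w$ is obtained from $w^0$ by adding any number of lines, then $G(w)$ is double-critical, has independence number $3$, and has chromatic number $\frac13\sum w_x+2$.

*Proof.* Take $u\in X$. By (X1), $-2u\notin X$, so by (X3) we have $\tau+2u=c+d$ with $c,d\in X$. The vector $n=2e_u-e_c-e_d$ satisfies $\sum n_x=0$ and $\sum n_xx=-\tau$.

For each pair $x,y$ as in (X3), fix $a,b\in X$ with $\tau+x+y=a+b$. By (X4), $n-e_x-e_y+e_a+e_b$ is an integer combination of lines. Let $w^0$ be $n$ plus a large multiple of the sum of all lines. Then all entries of $w^0$ are at least $2$, and each vector $w^0-e_x-e_y+e_a+e_b$ is a non-negative integer combination of lines. The same holds for $w$. Write $\sum w_x=3m$.

Two points lie on at most one line. So (X1) shows that the labels of a stable set are distinct and are contained in a line. In particular, $\alpha(G(w))=3$.

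Suppose that $G(w)$ has an $(m+1)$-colouring. Complete the label set of each colour class to a line. This adds exactly three labels in all, and their sum is $-\sum w_xx=\tau$. This contradicts (X2), so $\chi(G(w))\ge m+2$.

Now take an edge whose ends have labels $x,y$. Then $-x-y\notin X$, and $w-e_x-e_y+e_a+e_b$ is a sum of exactly $m$ lines. So deleting the two ends leaves an $m$-colourable graph, and $\chi(G(w))=m+2$.

A component of chromatic number $m+2$ must therefore contain every edge. There are no isolated vertices, so $G(w)$ is connected. ∎

## 7. A set satisfying (X1)–(X4)

The set will consist of punctured rows in three directions of a finite plane, together with a few special points. The use of punctured rows recalls constructions of small complete sum-free sets. The use of vectors of equal length is Behrend's device.

### Definition

Fix a finite set $W\subseteq\mathbb Z^d$ of non-zero vectors of equal length that contains a triple with sum zero. Put $\nu=|W|$. Three vectors suffice for everything except the bound $\omega\le\varepsilon k$.

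Indices $i$ are read modulo $3$. Let
$$\Pi=\{x\in\mathbb Z^3:x_0+x_1+x_2=0\},\qquad\Lambda=\mathbb Z_3\times\Pi/q\Pi,\qquad\tau=(1,0),$$
where $q$ will be chosen last. The two components of an element of $\Lambda$ are its *class* and its *vector*. Its *coordinates* are those of its vector, and are compared modulo $q$.

Let $M$ be a large integer. For each $i$ we choose the following integer parameters:

- vectors $a_i,b_i\in[1,M]^d$;
- for each $v\in W$, a set $R_i(v)$ of $\nu+2$ *low* numbers in $[10M,11M]$;
- $3\nu+4$ *high* numbers in $[20M,21M]$.

Let $R_i$ be the set of all these low and high numbers.

For $v\in W$, define a *special point* $z$ of class $i$ by $z_i=a_i\cdot v$ and $z_{i+1}=b_i\cdot v$, and put $R(z)=R_i(v)$. Let $Z_i$ be the set of these points. Let $Y_i$ be the set of points $x$ of class $i$ with $x_i\in R_i$; these are the *ordinary points*. Put $Y=\bigcup Y_i$ and $Z=\bigcup Z_i$.

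Regard the elements of the $R_i$ and the coordinates of the special points as linear forms in the parameters, and call them *basic forms*. We require:

- **(G1)** A signed sum of at most eight basic forms vanishes modulo $q$ only if it is identically zero.
- **(G2)** For each $i$, the differences of the elements of $R_i$ have greatest common divisor $1$.

To achieve this, choose the parameters independently and uniformly. As $M\to\infty$, the probability that one of finitely many non-zero forms vanishes tends to $0$. The probability of (G2) stays bounded away from $0$, since two differences $r'-r$ and $r''-r$ are coprime with probability tending to $6/\pi^2$. Fix a good choice, and then take $q$ sufficiently large.

By (G1), distinct special points differ in every coordinate, and no coordinate of a special point lies in any $R_j$.

Consider three points of $Y\cup Z$, not necessarily distinct, whose vectors sum to zero. By looking at coordinate $j$, where $j$ is the class of an ordinary member, we see that (G1) excludes the following configurations:

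- exactly two special points;
- one special point and two ordinary points of the same class;
- three ordinary points of the same class.

If all three points are special, (G1) shows that they have the same class and come from a zero-sum triple of $W$. Taking classes into account gives:

- **(T0)** A triple in $Y\cup Z$ with sum $0$ either has one point of each class and at most one special point, or lies in some $Z_i$ and comes from a zero-sum triple of $W$.
- **(T1)** A triple in $Y\cup Z$ with sum $\tau$ has classes $i,i,i+1$. Either it is entirely ordinary, or it consists of $z\in Z_i$, $x\in Y_i$ and $y\in Y_{i+1}$.

Obtain $X$ from $Y\cup Z$ by deleting every $x\in Y_i$ that satisfies one of the following.

- **(D1)** $x_{i-1}\in-(R_{i-1}+R_{i-1})$.
- **(D2)** $x_{i+1}\in R_{i+1}$.
- **(D3)** $x_{i-1}\in-z_{i-1}-R(z)$ for some $z\in Z_{i-1}$.
- **(D4)** $x_{i+1}\in-z_{i+1}-R_{i+1}$ and $x_i\notin R(z)$ for some $z\in Z_i$.

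Each coordinate of a deleted point is a signed sum of at most three basic forms. So these coordinates have integer representatives bounded independently of $q$, and the number of deleted points is bounded independently of $q$.

**Lemma 9.** Let $u\in\Pi/q\Pi$ satisfy $u_i\notin R_i$, and suppose that $u$ is not the vector of a point of $Z_i$. Then there are $x\in X\cap Y_i$ and $y\in X\cap Y_{i+1}$, with $x_i$ low and $y_{i+1}$ high, whose vectors sum to $-u$.

*Proof.* For $r\in R_i$ and $r'\in R_{i+1}$, consider the points with
$$(x_i,x_{i+1},x_{i-1})=(r,\ -u_{i+1}-r',\ u_{i+1}+r'-r),$$
$$(y_i,y_{i+1},y_{i-1})=(-u_i-r,\ r',\ u_i+r-r').$$
We choose $r,r'$ so that neither point is deleted. By (G1), a non-zero residue is a difference of two elements of $R_j$ in at most one way.

If some $z\in Z_i$ has $z_{i+1}=u_{i+1}$, call it $z^*$. Otherwise take any $z^*\in Z_i$ with $z^*_i\ne u_i$. In both cases $z_i^*\ne u_i$, and $z_{i+1}\ne u_{i+1}$ for all other $z\in Z_i$.

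We first choose $r\in R(z^*)$.

- If $y$ satisfies (D1), then $u_i=\rho+\rho'-r$ with $\rho,\rho'\in R_i$. Here $r\ne\rho,\rho'$, because $u_i\notin R_i$. By (G1), this happens for at most one $r$.
- If $y$ satisfies (D3) for $z\in Z_i$, then $u_i-z_i=\rho-r$ with $\rho\in R(z)$. We have $\rho\ne r$, since either $z=z^*$ and $u_i\ne z_i$, or $R(z)$ is disjoint from $R(z^*)$. So each $z$ excludes at most one $r$.

Since $|R(z^*)|=\nu+2$, some $r$ avoids both rules. Fix it. The remaining rules exclude few values of $r'$.

- Rule (D2) for $x$ says $-u_{i+1}\in r'+R_{i+1}$. It excludes at most two values.
- Rule (D4) for $x$ cannot hold for $z^*$. For each other $z\in Z_i$, it requires $0\ne u_{i+1}-z_{i+1}\in R_{i+1}-r'$, which excludes at most one value.
- Rules (D1) and (D3) for $x$, and (D2) and (D4) for $y$, give $2+2\nu$ conditions, counting each $z$ separately. If two values of $r'$ satisfy the same condition, their difference is a signed sum of at most four elements of $R_{i-1}$. By (G1) the two values are equal.

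At most $3\nu+3$ values are excluded, so some high $r'$ remains. ∎

If $u\in X$ has class $i-1$, its vector satisfies the hypotheses of Lemma 9, by (D2) and (G1). Hence:

**(L)** Every point of $X$ of class $i-1$ lies on a line with ordinary points $x\in Y_i$ and $y\in Y_{i+1}$ such that $x_i$ is low and $y_{i+1}$ is high.

### Proof of (X1)

The vectors of $W$ have equal length, so (T0) shows that every line has three distinct points. By (L), every point lies on a line. Now take three pairwise collinear points.

Suppose first that their classes are different. Call them $x^0,x^1,x^2$ according to class, and let $\sigma$ be their sum. For each $i$, the point $x^i-\sigma$ completes the other two to a line. It therefore lies in $X$ and has class $i$. Thus $\sigma_i$ is a difference of two basic forms involving only $R_i$ and $a_i$. Since $\sigma_0+\sigma_1+\sigma_2=0$, (G1) gives $\sigma=0$.

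Suppose next that two of the points, $z$ and $z'$, have the same class $i$. They are special by (T0). Let $y$ be the third point.

If $y$ has class $j\ne i$, then $-z-y$ and $-z'-y$ are ordinary points of the remaining class $l$. So $z_l-z'_l\in R_l-R_l$, contrary to (G1). Hence all three points lie in $Z_i$. The corresponding vectors of $W$ have equal length and pairwise angles of $120^\circ$, so they sum to zero.

### Proof of (X2)

Apply (T1). If the triple is entirely ordinary, its point of class $i+1$ is deleted by (D1). In a triple $z,x,y$, the point $y$ is deleted by (D3) if $x_i\in R(z)$, and $x$ is deleted by (D4) otherwise. This proves (X2).

We also note that *exactly one* point of such a triple $z,x,y$ is deleted. Say that $x\in Y_j$ is *attached* to $z$ if either

- $z\in Z_{j-1}$ and $x_{j-1}\in-z_{j-1}-R_{j-1}$, or
- $z\in Z_j$ and $x_{j+1}\in-z_{j+1}-R_{j+1}$.

By (G1), a point is attached to at most one special point, and an attached point satisfies neither (D1) nor (D2). Both ordinary points of the triple are attached to $z$. So only the rules for this $z$ can apply to them, and those rules delete exactly one.

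### Proof of (X3)

Let $u=-x-y\notin X$ have class $i$. We need $a,b\in X$ with $u+a+b=\tau$.

If $u\notin Y$, Lemma 9 gives such points. If $u$ was deleted by (D3) or (D4), it belongs to a triple with sum $\tau$ that contains a special point. As just shown, the other two points of that triple lie in $X$.

If $u$ was deleted by (D1), write $u_{i-1}=-r-r'$ with $r,r'\in R_{i-1}$. For each of the $q$ points $a\in Y_{i-1}$ with $a_{i-1}=r$, the point $b=\tau-u-a$ also lies in $Y_{i-1}$. Only boundedly many of these pairs contain a deleted point, so some pair lies in $X$.

Finally, $u$ cannot be a point of $Y_i$ satisfying (D2). Suppose it were. By (T0), we may assume that $x$ and $y$ have classes $i+1$ and $i+2$. If both are ordinary, then $y_{i+1}\in-(R_{i+1}+R_{i+1})$, so $y$ is deleted by (D1), a contradiction. Otherwise one is special and the other is ordinary, say of class $j$. Then coordinate $j$ of the special point is a signed sum of at most three elements of $R_0\cup R_1\cup R_2$, contrary to (G1).

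### Proof of (X4)

Let $A$ be the quotient of $\mathbb Z^X$ by the subgroup generated by the lines. Let $f(x)\in A$ be the image of $e_x$. It suffices to show that
$$f(x)=\psi(x)+c\qquad(x\in X)\tag{5}$$
for some homomorphism $\psi:\Lambda\to A$ and some $c\in A$ with $3c=0$. Indeed, (5) gives $\sum n_xf(x)=0$ for every $n$ as in (X4).

For $r\in R_i$ and $a\in\mathbb Z$, let $P_i(r,a)\in\Pi$ have coordinate $i$ equal to $r$ and coordinate $i+1$ equal to $a$. Let $f_i(r,a)$ be the value of $f$ at the corresponding point of $Y_i$, provided that point is not deleted. This value is defined for $C<a<q-C$, where $C$ does not depend on $q$.

The vectors $P_0(r_0,a)$, $P_1(r_1,a+r_0-r_2)$ and $P_2(r_2,a+r_1-r_2)$ sum to zero in $\Pi$. So
$$f_0(r_0,a)+f_1(r_1,a+r_0-r_2)+f_2(r_2,a+r_1-r_2)=0\tag{6}$$
whenever the three terms are defined. The same holds after any cyclic shift of the indices.

*The middle range.* Fix $a$ and $r_1$ in (6), and take a mixed difference in $r_0$ and $r_2$. The first and third terms disappear. Writing $S$ for the shift $a\mapsto a+1$, we obtain
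$$(S^{\lambda}-1)(S^{\mu}-1)f_1(r_1,\cdot)=0\qquad(\lambda\in R_0-R_0,\ \mu\in R_2-R_2)$$
on $[0,q]$, except within a bounded distance of the endpoints.

By (G2), the elements $S^\lambda-1$ generate the ideal $(S-1)$ of $\mathbb Z[S,S^{-1}]$, and so do the elements $S^\mu-1$. Hence $(S-1)^2$ is a combination of the displayed operators, with coefficients independent of $q$. By symmetry, and since $q$ is large, each $f_i(r,\cdot)$ is affine on $[q/4,3q/4]$. Let $\eta_{i,r}$ be its slope.

Equation (6) gives $\eta_{0,r_0}+\eta_{1,r_1}+\eta_{2,r_2}=0$ for all $r_0,r_1,r_2$. So $\eta_{i,r}=\eta_i$ does not depend on $r$.

The vectors $d_i=P_i(r,a+1)-P_i(r,a)$ sum to zero, and $d_0,d_1$ form a basis of $\Pi$. Hence there is a homomorphism $\varphi:\Pi\to A$ with $\varphi(d_i)=\eta_i$ for all $i$. In the middle range, $f_i(r,a)-\varphi(P_i(r,a))$ does not depend on $a$, and by (6) it does not depend on $r$ either. Thus
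$$f_i(r,a)=\varphi(P_i(r,a))+c_i,\qquad c_0+c_1+c_2=0,\tag{7}$$
for $q/4\le a\le3q/4$.

*Crossing the deleted points.* Give $P_i(r,a)$ the *height* $2a+r$. Formula (7) holds at all heights in $[q-22M,q]$.

Suppose that $r_1$ is low and $r_2$ is high in (6). Then the first point is higher than the other two by $2r_2-r_0-r_1$ and $r_0+r_2-2r_1$ respectively. Both numbers lie in $[8M,22M]$. By (L), every undeleted point of class $0$ is the first point of such a relation with all terms defined. The other classes are symmetric. By induction on height, (7) holds for every undeleted point of height at least $q$.

*Conclusion.* The function $f_i(r,\cdot)$ has period $q$, so $q\varphi(d_i)=0$. Hence $\varphi$ descends to $\Pi/q\Pi$. Every ordinary point has representatives of arbitrarily large height. So $f(x)=\varphi(x)+c_i$ for all ordinary $x\in X$ of class $i$, where $\varphi$ is applied to the vector of $x$. By (L), the same formula holds for special points.

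Each $Z_i$ contains a line, which gives $3c_i=0$. Together with $c_0+c_1+c_2=0$, this gives $c_i=c_0+i(c_1-c_0)$. So (5) holds with $\psi(i,x)=\varphi(x)+i(c_1-c_0)$ and $c=c_0$. ∎

## 8. Proof of Theorem 2

Lemma 8 and Section 7 give, for all large $k$, a double-critical $k$-chromatic graph with $3k-6$ vertices and independence number $3$. It remains to make the clique number small.

We use a special case of the theorem of Frankl and Rödl on forbidden distances [6]. It gives $\eta>0$ such that, for all large $D$ divisible by $8$, a subset of $\{\pm1\}^D$ with no two points at Hamming distance $3D/4$ has at most $(2-\eta)^D$ elements. Fix such a $D$ with $(1-\eta/2)^D\le\varepsilon/4$.

Let $W$ be the set of all vectors of squared length $D$ in $\mathbb Z^{3D/2}$. Let $W_0$ consist of those with entries in $\{0,\pm1\}$. Repeating each of $(1,-1,0)$, $(0,1,-1)$ and $(-1,0,1)$ exactly $D/2$ times gives a zero-sum triple in $W_0$.

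Identify $W$ with $Z_0$, and let $\mathcal L$ be the set of lines contained in $W_0$. Signed permutations act transitively on $W_0$. So all points of $W_0$ lie on equally many lines of $\mathcal L$.

Grouping vectors by support partitions $W_0$ into copies of $\{\pm1\}^D$. Two vectors $u,v$ at Hamming distance $3D/4$ in one copy have inner product $-D/2$. Then $-u-v\in W$, so they are collinear. A set of pairwise non-collinear points therefore contains at most $\varepsilon|W_0|/4$ points of $W_0$. It meets at most $3\varepsilon|\mathcal L|/4$ lines of $\mathcal L$, each in one point.

The labels of a clique of $G(w)$ form such a set. Starting from $w^0$, add the lines of $\mathcal L$ one at a time, in cyclic order, until $\sum w_x=3k-6$. Then
$$\omega(G(w))\le\tfrac34\varepsilon k+O(1)\le\varepsilon k$$
for all large $k$. ∎

## 9. What remains open

Our examples are very large, and we have not tried to minimise them. The least chromatic number of a non-complete double-critical graph is unknown; it is at least six [9, 12]. Theorem 1 needs $t$ to be large in terms of $s$, so it does not decide the balanced case $s=t$. Our constructions also leave open the conjecture for claw-free graphs, although Theorem 2 shows that it fails for graphs with no induced $K_{1,4}$.
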